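\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Th}[Lem]{Theorem}
\newtheorem{Prop}[Lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Wetting line and layering transitions]{The wetting line of an SOS interface, and layering up to the roughening temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solid-on-solid interface above an attractive wall in three dimensional space is considered without any low temperature assumption. At every temperature the wetting transition is continuous and takes place exactly on the line that Chalker found as a bound. At every temperature below the roughening temperature it is preceded by infinitely many first order layering transitions.
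\end{abstract}
\maketitle

\section{Introduction and results}

An interface above a horizontal wall is described by integer heights $\phi_x\ge0$, $x\in\Z^2$. In a finite box $\La$, with the heights outside fixed to a boundary condition $\bar\phi$, its energy is given by
\begin{equation}\label{H}
\beta H_\La(\phi\mid\bar\phi)=b\sum_{\langle x,x'\rangle\cap\La\ne\emptyset}|\phi_x-\phi_{x'}|-u\sum_{x\in\La}\delta(\phi_x),
\end{equation}
where $\delta$ is the indicator function of $0$. This is the model of Alexander, Dunlop and Miracle-Sol\'e \cite{ADM}, in whose notation $b=2\beta J$, $u=2\beta(J-K)$ and $t=e^{-2b}$. Let $\mu_\La(\cdot\mid\bar\phi)$ be the Gibbs measure and $\Xi(\La,\bar\phi)$ the partition function. Let $Z(\La)$ be the partition function of the ordinary SOS model, with heights in $\Z$, no wall, and boundary condition $0$. We set
\begin{equation}\label{F}
F(u)=\lim_{\La\to\Z^2}\frac1{|\La|}\ln\frac{\Xi(\La,0)}{Z(\La)},\qquad
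\rho_0(u)=\lim_{\La\to\Z^2}\mu_\La(\phi_0=0\mid0).
\end{equation}
The limits are taken along squares, and exist by supermultiplicativity and by the FKG inequality. The quantity $F/\beta$ is the surface tension gained by binding the interface to the wall. Partial wetting means $F>0$, and complete wetting $F=0$.

The roughening point $b_R$ is the infimum of the $b$ for which the variance of $\phi_0$ in the ordinary model is bounded uniformly in $\La$. One has $0<b_R<\infty$, see \cite{FS}. We also write
\begin{equation}\label{uw}
u_w=-\ln(1-t^2)=-\ln(1-e^{-4b}),\qquad v=u-u_w .
\end{equation}

Let us recall what is known. Chalker \cite{Ch} proved, for all $b$, that $\rho_0=0$ when $v<0$, and that $\rho_0>0$ when $u$ exceeds a second value, larger than $\ln16$. The main theorem of \cite{ADM} concerns the windows $(2+\ep)t^{n+3}<v<(2-\ep)t^{n+2}$, for $t<t_0(n,\ep)$. There the free energy is analytic, the translation invariant Gibbs state is unique and lies at level $n$, and $\rho_0>0$. Lacoin \cite{L1} showed that the wetting transition is at $v=0$, with $F$ of order $v^3$, provided that the Peierls sum over contours converges. This requires $b$ to exceed a number between $\ln2$ and $\ln3$. In \cite{L2} he obtained the whole infinite sequence of layering transitions for $b$ sufficiently large. The interface on the line $v=0$ is described in \cite{CGL}, also for large $b$.

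Here we remove the low temperature hypothesis, first for wetting and then for layering.

\begin{Th}\label{Th1}
For every $b>0$ the following statements hold.

(1) Each of the conditions $F(u)>0$, $\rho_0(u)>0$, and the existence of a Gibbs state, is equivalent to $u>-\ln(1-t^2)$.

(2) For such $u$ the boundary condition $0$ gives a translation invariant and mixing Gibbs state $\mu_u$, and $\rho_0$ is the right derivative of $F$. If $\rho_0$ is continuous at $u$, then $\mu_u$ is the only translation invariant Gibbs state with integrable gradient.

(3) As $v\downarrow0$ we have $\rho_0(u_w+v)=O(v^2)$ and
\begin{equation}\label{crit}
v^{\nu+o(1)}\le F(u_w+v)\le Cv^3,\qquad
\nu=\begin{cases}12/(4-3\omega)&\text{if }\omega\le8/9,\\
\big(1-\sqrt{\omega/2}\big)^{-2}&\text{if }\omega\ge8/9.\end{cases}
\end{equation}
The number $\omega=\omega(b)$, defined in \eqref{a} below, satisfies $0\le\omega\le28/(5\pi)<2$. For $b>b_R$ it vanishes, so that $F=v^{3+o(1)}$.
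\end{Th}

We denote by $[\phi]_Q$ the average of the heights over a finite set $Q$.

\begin{Th}\label{Th2}
Let $b>b_R$ and $0<\ep<1/4$. There exist a square $Q$, a number $v_0>0$, and a nonincreasing, right continuous, integer valued function $n(u)$ on $(u_w,u_w+v_0)$, such that the following statements hold.

(1) The state $\mu_u$ lies at level $n(u)$, in the sense that
\begin{equation}\label{level}
\mu_u\big(\,|[\phi]_Q-n(u)|<\ep\,\big)\ge1-\ep .
\end{equation}

(2) We have $n(u)\to\infty$ as $u\downarrow u_w$. Thus the jumps of $n$ form an infinite sequence $u_1>u_2>\cdots$ with limit $u_w$.

(3) At each $u_i$ the density $\rho_0$ is discontinuous, $F$ is not differentiable, and two translation invariant Gibbs states coexist, lying at the levels $n(u_i)$ and $n(u_i-)$.
\end{Th}

\noindent{\bf Remarks: }
\begin{enumerate}
\item
Theorem \ref{Th1} closes the gap between Chalker's two bounds at all temperatures, the rough phase included. Its new content is that $F>0$ for every $v>0$, together with \eqref{crit}. The assertions on Gibbs states then follow by FKG arguments of a familiar kind, as in \cite{L2}.

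\item
It is asked in \cite{ADM} where the layering lines end. By Theorem \ref{Th2}, infinitely many transitions are still present at any temperature below the roughening temperature.

\item
The number $\omega$ is the capillary parameter of Br\'ezin, Halperin and Leibler \cite{BHL}. Their theory predicts that fluctuations displace the wetting line only if $\omega>2$, and the second formula for $\nu$ is their exponent for the intermediate regime. We expect the lower bound in \eqref{crit} to be sharp also when $\omega>0$, but we do not prove this.

\item
At low temperature, \cite{ADM} and \cite{L2} give more precise information than Theorem \ref{Th2}. We do not show that $n(u)$ moves by unit steps, or that $F$ is smooth between the $u_i$.

\item
On $\Z^d$, $d\ge3$, the wetting point is $-\ln(1-e^{-2db})$ for all $b$, as was hoped in \cite{L1}. This case is much easier, and is treated at the end of Section \ref{PT1}.
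\end{enumerate}

The starting point is Lacoin's representation \cite{L1}, in which the wall is removed, an isolated site below it earns $v$, and adjacent sites below it are penalized. One has to place the free interface at a height where isolated spikes are frequent and double spikes are rare. In the rough phase this needs the exact logarithmic asymptotics of exponential moments (Proposition \ref{Prop1}). For layering one also needs to know that block averages of a smooth interface are close to integers (Proposition \ref{Prop2}). Reflection positivity then takes the place of cluster expansions, and the transitions are found in the manner of Koteck\'y and Shlosman \cite{KS}.

The inequalities of Section \ref{GM} are SOS versions of those of Ginibre \cite{Gi} and of Regev and Stephens-Davidowitz \cite{RS}. Such inequalities were applied to height functions in \cite{AHPS} and \cite{EL2}. For the discrete Gaussian model, a coefficient defined on free squares as in \eqref{a} is used in \cite{OA} to prove a Gaussian limit throughout the rough phase, and localization when the coefficient vanishes. That work is the closest one to our two propositions. Spectral representations also underlie the Gaussian limit of the six-vertex model \cite{DKLM}. Section \ref{PP2} combines the method of McBryan and Spencer \cite{MS} with the path reversal of van Engelenburg and Lis \cite{EL1}.

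Throughout, $C$ and $c$ are positive constants which may depend on $b$ and on other parameters that have been fixed, but not on the volume.

\section{Gradient models}\label{GM}

The edges are oriented as $(x,x+e_i)$, $i=1,2$, and $\nabla\phi$ is the family of increments of $\phi$ along them. A \emph{flow} is a real or complex function $j$ on the edges, and $j\cdot\eta=\sum_ej_e\eta_e$.

Let $\Ga$ be a finite set of edges and $\mL$ a subgroup of $\Z^\Ga$. We give $\eta\in\mL$ the weight $W(\eta)=\exp(-b\sum_e|\eta_e|)$. Let $Z_\mL$ be the total weight and $\av{\cdot}_\mL$ the corresponding expectation, and put
\[
M_\mL(j)=\av{e^{j\cdot\eta}}_\mL,\qquad V_\mL(j)=\av{|j\cdot\eta|^2}_\mL .
\]
A function is of \emph{negative type} if it has the form $D(\eta)=\int(1-\cos\theta\cdot\eta)\,m(d\theta)$ with $m$ a finite positive measure.

\begin{Lem}\label{ineq}
Let $\mL'\subset\mL$ be subgroups, $j$ a real flow with $\|j\|_\infty<b$, and $D$ a function of negative type.

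(i) For every $\xi\in\mL$,
\[
\sum_{\eta\in\xi+\mL'}W(\eta)e^{j\cdot\eta}\le Z_{\mL'}M_\mL(j).
\]
In particular $M_{\mL'}(j)\le M_\mL(j)$, and $V_{\mL'}\le V_\mL$ on all flows.

(ii) $\ln M_\mL(j)\ge\frac12V_\mL(j)$.

(iii) $\av{D}_{\mL'}\le\av{D}_\mL$ and $\av{e^D}_{\mL'}\le\av{e^D}_\mL/\av{e^{-D}}_\mL$.

(iv) $V_\mL$ is nonincreasing in $b$.
\end{Lem}

\begin{proof}
Take $\eta$ and $\eta'$ independent, with the laws associated to $\mL$ and $\mL'$, and put $p=\eta+\eta'$, $q=\eta-\eta'$. Since $|\eta_e|+|\eta'_e|=\max(|p_e|,|q_e|)$, the law of $(p,q)$ on $\mL\times\mL$ is proportional to
\[
\mK(p,q)=\mathbf 1\{p-q\in2\mL'\}\prod_e\min\big(e^{-b|p_e|},e^{-b|q_e|}\big).
\]
Each factor is a positive semidefinite kernel, and products of such kernels are again positive semidefinite. Hence every integrable positive semidefinite kernel in $(p,q)$ has a nonnegative mean. In particular the form $(f,g)=\mathbf E\,f(p)\overline{g(q)}$ obeys the Cauchy--Schwarz inequality.

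Take first $\mL'=\mL$ and write $M=M_\mL$. For $f(p)=e^{j\cdot p/2}$ we have $(f,1)=M(j/2)^2$ and $(f,f)=M(j)$. So $\ln M(j)\ge4\ln M(j/2)$, and iteration gives (ii). For $f(p)=e^{(j+i\theta)\cdot p/2}$, $\theta$ real, we have $(f,\bar f)=M(j+i\theta)$ and $(f,f)=(\bar f,\bar f)=M(j)M(i\theta)$. Therefore
\begin{equation}\label{complex}
|M(j+i\theta)|\le M(j)M(i\theta).
\end{equation}

For general $\mL'$, the indicator function of $\xi+\mL'$ is $\int e^{i\theta\cdot(\eta-\xi)}d\theta$, where $d\theta$ is the Haar measure on the annihilator of $\mL'$ in $(\mathbf R/2\pi\Z)^\Ga$. By \eqref{complex} the sum in (i) is at most $Z_\mL M(j)\int M(i\theta)d\theta=M(j)Z_{\mL'}$. The statement on $V$ follows by expanding at $j=0$ and treating real and imaginary parts separately.

The kernel
\[
D(\eta)-D(\eta')=2\int\sin(\theta\cdot p/2)\sin(\theta\cdot q/2)\,m(d\theta)
\]
is positive semidefinite, and so is its hyperbolic sine. This gives the first part of (iii) and $\av{e^D}_\mL\av{e^{-D}}_{\mL'}\ge\av{e^{-D}}_\mL\av{e^D}_{\mL'}$. The second part follows since $D\ge0$.

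For (iv), take $\mL'=\mL$ and give $\eta'$ a coupling $b'>b$. This multiplies $\mK$ by the positive semidefinite kernel $e^{-(b'-b)\|p-q\|_1/2}$, and $(j\cdot\eta)^2-(j\cdot\eta')^2=(j\cdot p)(j\cdot q)$.
\end{proof}

Comparing with the group $\Z^\Ga$ we obtain, for any $\mL$,
\begin{equation}\label{crude}
V_\mL(j)\le C\|j\|_2^2,\qquad\av{e^{b|\eta_e|/2}}_\mL\le C .
\end{equation}
By (i) with $j=0$, the most probable value of $\eta_e$ is $0$. By \eqref{crude} it has probability at least $e^{-C}$. Conditioning on one edge after another, we get
\begin{equation}\label{pin}
\av{\mathbf 1\{\eta=0\text{ on $n$ given edges}\}}_\mL\ge e^{-Cn},
\end{equation}
with $C$ locally uniform in $b$.

\section{Free ensembles}\label{FE}

For a finite graph $\Ga$, let $\mL_\Ga$ be the group of gradients of integer functions on its vertices. The corresponding measure is the \emph{free ensemble} on $\Ga$, and we write $\av{\cdot}_\Ga$, $Z_\Ga$, $M_\Ga$, $V_\Ga$. A set of sites stands for the graph that it induces, and $|\Ga|$ is the number of vertices.

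If the edges of $\Ga$ are partitioned into subgraphs $\Ga_i$, then $\mL_\Ga\subset\prod_i\mL_{\Ga_i}$. Lemma \ref{ineq}(i) gives
\begin{equation}\label{cut}
M_\Ga(j)\le\prod_iM_{\Ga_i}(j),\qquad V_\Ga(j)\le\sum_iV_{\Ga_i}(j).
\end{equation}
In particular, for real $j$ of finite support with $\|j\|_\infty<b$, the number $M_\Ga(j)$ decreases as $\Ga$ grows. Hence the free ensembles converge, with these exponential moments, to a law $P$ on gradients which does not depend on the way $\Ga$ exhausts $\Z^2$. We write $\av{\cdot}$ for its expectation. The measure $P$ has all the symmetries of the lattice. Its conditional laws in a box are those of the ordinary SOS model. As a limit of Markov measures on symmetric boxes, it is reflection positive with respect to every horizontal or vertical line of sites.

Let $j_1$ be the flow equal to $1$ on horizontal edges and $0$ on vertical ones. Taking the limit along squares, we define
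\begin{equation}\label{a}
a=\lim_{\Ga\to\Z^2}\frac{V_\Ga(j_1)}{|\Ga|},\qquad\sigma^2=\frac a{2\pi},\qquad\omega=8b^2\sigma^2 .
\end{equation}
The first proposition says that on the scale $L$ the height behaves like a Gaussian variable of variance $\sigma^2\ln L$, up to the point where spikes take over.

\begin{Prop}\label{Prop1}
For every $b>0$ the limit $a$ exists and $b^2a\le7/5$. Let $B=\{0,\dots,L\}^2$ and $\Phi_x=\phi_x-[\phi]_B$. As $L\to\infty$, uniformly in the neighboring sites $x,x'\in B$,
\begin{align}
\av{\Phi_x^2}&=(\sigma^2+o(1))\ln L,\label{var}\\
\ln\av{e^{\lambda\Phi_x}}&=\big(\tfrac12\lambda^2\sigma^2+o(1)\big)\ln L&&\text{for fixed }|\lambda|<4b,\label{one}\\
\ln\av{e^{\lambda(\Phi_x+\Phi_{x'})/2}}&=\big(\tfrac12\lambda^2\sigma^2+o(1)\big)\ln L&&\text{for fixed }|\lambda|<6b.\label{two}
\end{align}
\end{Prop}

Given an integer $R$, we call \emph{cells} the translates of $\{1,\dots,R-1\}^2$ by $R\Z^2$, and \emph{blocks} the translates of $\{1,\dots,2R-1\}^2$ by $R\Z^2$. A block $B$ contains four cells. Summing over them, we set
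\begin{equation}\label{DB}
D_B=\sum_Q\big(1-\cos2\pi[\phi]_Q\big)+\sum_{Q,Q'}\big(1-e^{-([\phi]_Q-[\phi]_{Q'})^2}\big).
\end{equation}
Since the heights are integers, $D_B$ depends only on $\nabla\phi$ in $B$. It is of negative type and is bounded uniformly in $R$. It is small exactly when the four averages are close to one and the same integer.

\begin{Prop}\label{Prop2}
If $b>b_R$, then $a=0$, and $\av{D_B}_B\to0$ as $R\to\infty$.
\end{Prop}

\section{Proof of Proposition \ref{Prop1}}\label{PP1}

By a rectangle we mean the lattice points of a rectangle with sides parallel either to the axes or to the diagonals. For $k\in(-\pi,\pi]^2$ and $\xi\in\mathbf C^2$, let $j_{k,\xi}$ be the flow with value $\xi_ie^{ik\cdot x}$ on $(x,x+e_i)$.

If the shorter side of a rectangle $\Ga$ is $\ell$, a periodic family of disjoint translates of $\Ga$ covers all but a fraction $O(1/\ell)$ of the edges. Cutting a much larger rectangle $\Ga'$ into such translates and single edges, we get from \eqref{cut}
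\begin{equation}\label{fekete}
\limsup_{\Ga'}\frac{V_{\Ga'}(j_{k,\xi})}{|\Ga'|}\le\frac{V_\Ga(j_{k,\xi})}{|\Ga|}+\frac{C|\xi|^2}\ell .
\end{equation}
Hence $V_\Ga(j_{k,\xi})/|\Ga|$ has a limit $S(k,\xi)$ as $\ell\to\infty$, for every $k$, and the limit does not depend on the shape or orientation of $\Ga$. It is a nonnegative Hermitian form in $\xi$, bounded by $C|\xi|^2$. In particular $a$ exists, and $S(0,\xi)=a|\xi|^2$ by the symmetries of the square.

Put $\zeta_i=e^{-ik_i}-1$, $z_i=|\zeta_i|^2=2-2\cos k_i$ and $z=z_1+z_2$. For $\xi=(-\zeta_2,\zeta_1)$, the flow $j_{k,\xi}$ is the sum of the unit circulations around the faces, with coefficients $e^{ik\cdot x}$. Then only boundary edges contribute to $j_{k,\xi}\cdot\nabla\phi$ in a square, and $S(k,\xi)=0$ by \eqref{crude}. For $k\ne0$ we can therefore write
\[
S(k,\xi)=G(k)\,|\xi_1\zeta_1+\xi_2\zeta_2|^2 .
\]
The function $G$ has the lattice symmetries. Taking $\xi=\bar\zeta$, and using the continuity in $k$ of the right side of \eqref{fekete}, we find
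\begin{equation}\label{usc}
zG(k)\le C,\qquad\limsup_{k\to0}zG(k)\le a .
\end{equation}

The Fourier coefficients of $k\mapsto V_\Ga(j_{k,\xi})/|\Ga|$ are spatial averages of covariances in $\Ga$, and these tend to the covariances under $P$. By dominated convergence, $S$ is the spectral density of $P$. So, for $f$ of finite support and zero sum,
\begin{equation}\label{spectral}
\Big\langle\Big(\sum_xf_x\phi_x\Big)^2\Big\rangle=\int|\hat f(k)|^2G(k)\frac{dk}{(2\pi)^2}.
\end{equation}

\begin{Lem}\label{Glim}
We have $zG(k)\to a$ as $k\to0$ with $k_1k_2\ne0$.
\end{Lem}

\begin{proof}
We use two strips. The first is $\{0,\dots,n\}\times\{1,\dots,m\}$. Its sections are the columns $x_1=l$, and $X_l$ is the sum of $e^{ik_2x_2}\eta_{(x,x+e_1)}$ over section $l$. The second is $\{0\le x_1+x_2\le2n,\ |x_1-x_2|\le2m\}$. Its sections are the diagonals $x_1+x_2=2l$, and $X_l$ is the sum of $\eta$ over all edges between sections $l$ and $l+1$.

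In both cases let $T(\alpha,\alpha')$ be the total weight of the gradients between two consecutive sections whose heights, each taken modulo a constant, are $\alpha$ and $\alpha'$. An edge inside a section contributes the square root of its weight. Define $T_X$ and $T_{|X|^2}$ in the same way, with a factor $X_l$ or $|X_l|^2$ inserted. These matrices have summable entries. The reflection exchanging the two sections shows that $T$ is symmetric and $T_X$ is antisymmetric. Moreover $T$ is positive semidefinite. In the first strip this holds because $e^{-b|\cdot|}$ is a positive definite function. In the second it holds because $T=AA^*$, where $A$ leads from a section to the intermediate diagonal.

The operator $T$ is compact and has strictly positive entries. After normalization its largest eigenvalue is $1$ and is simple, with a positive unit eigenvector $\Omega$, and the remaining spectrum lies in some $[0,r]$ with $0<r<1$. Antisymmetry gives $(\Omega,T_X\Omega)=0$. It follows that, for $l\le l'$, the mean of $\bar X_lX_{l'}$ in the strip is
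\[
c_{l'-l}+O\big(r^{l+n-l'}+r^{l'-l}(r^l+r^{n-l'})\big),
\]
where $c_0=(\Omega,T_{|X|^2}\Omega)$ and, for $l\ge1$,
\[
c_l=-(T_X\Omega,T^{l-1}T_X\Omega)=-\int_{[0,r]}\lambda^{l-1}\pi(d\lambda)
\]
with a positive measure $\pi$. The errors have a bounded sum. So the mean of $n^{-1}|\sum_le^{i\theta l}X_l|^2$ tends, as $n\to\infty$, to $s(\theta)=c_0+2\sum_{l\ge1}c_l\cos l\theta$. With $y=2-2\cos\theta$, summation of the geometric series gives
\begin{equation}\label{stieltjes}
s(\theta)=s(0)+y\int\frac{1+\lambda}{1-\lambda}\,\frac{\pi(d\lambda)}{(1-\lambda)^2+\lambda y},\qquad s(0)\ge0 .
\end{equation}
We draw one consequence from each strip, dividing by the width and letting $m\to\infty$.

In the second strip we use $s(\theta)\ge s(0)$. The flow that defines $\sum_le^{i\theta l}X_l$ differs by at most $|\theta|/2$ on each edge from $j_{k,(1,1)}$, where $k=(\theta/2,\theta/2)$. By \eqref{crude},
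\[
\sqrt{2zG(k)}=\sqrt{S(k,(1,1))}\ge\sqrt{S(0,(1,1))}-C|\theta|=\sqrt{2a}-C|\theta| .
\]
With \eqref{usc} this proves the lemma on the diagonal.

In the first strip we take $\theta=k_1$, so that $y=z_1$. By \eqref{stieltjes}, $g=s/y$ is a positive combination of reciprocals of positive affine functions of $y$. The Cauchy--Schwarz inequality gives $2g'^2\le gg''$, that is, $1/g$ is concave. Since $S(k,(1,0))=z_1G(k)$, the function $1/G$, with values in $(0,\infty]$, is concave in $z_1>0$ for every fixed $k_2$.

By \eqref{usc} and symmetry we may now assume $a>0$ and $z_1\ge z_2>0$. We apply the concavity at the three points $0+$, $z_2$ and $z_1$, using \eqref{usc} at the first and the diagonal bound at the second. For $0<\ep<a$ and small $k$ this gives
\[
\frac{2z_2}{a-\ep}\ge\Big(1-\frac{z_2}{z_1}\Big)\frac{z_2}{a+\ep}+\frac{z_2}{z_1}\,\frac1{G(k)} .
\]
Thus $1/G(k)\le2z_1/(a-\ep)-(z_1-z_2)/(a+\ep)=(1/a+O(\ep))z$.
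\end{proof}

We turn to upper bounds on exponential moments. A \emph{grid} of mesh $\ell$ is a partition of $\Z^2$ into the translates by $\ell\Z^2$ of a square of $\ell^2$ sites. Let $M^\#(j)$ be the product in \eqref{cut} when the $\Ga_i$ are these squares and the single edges between them. We write $\nabla j$ for the discrete gradient of the two components of $j$.

\begin{Lem}\label{grid}
Given $\ep>0$ and $b'<b$, there exist $\ell$ and $C$ such that, for every grid of mesh $\ell$ and every real flow of finite support with $\|j\|_\infty\le b'$,
\[
\ln M^\#(j)\le\tfrac12(a+\ep)\|j\|_2^2+C\|\nabla j\|_2^2+C\|j\|_4^4 .
\]
\end{Lem}

\begin{proof}
It suffices to consider one square together with the single edges on its right and upper sides. There $\ln M^\#$ is a smooth even function on a compact set of flows. So it is at most $\frac12V(j)+C\|j\|_4^4$, where $V$ is the corresponding variance. Replace each component of $j$ by its mean, and call the result $\bar j$. For large $\ell$ we have $V(\bar j)\le(a+\ep/2)\|\bar j\|_2^2$ by the definition of $a$. Also $V(j-\bar j)\le C\|\nabla j\|_2^2$ by \eqref{crude} and the Poincar\'e inequality. The triangle inequality for $\sqrt V$ ends the proof.
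\end{proof}

The \emph{source} of a flow $j$ is the function $f$ such that $j\cdot\nabla\phi=\sum_xf_x\phi_x$ for all $\phi$ of finite support. Let $h$ be the harmonic flow with a unit source at $0$. It is a multiple of the gradient of the potential kernel, its Fourier transform is $\bar\zeta/z$, and $|h_{(x,x+e_i)}|\le C/(1+|x|)$, see \cite[Section 4.4]{LL}. Let $\pi_A$ be the uniform probability on a finite set $A$, and $\partial A$ the edge boundary of $A$.

\begin{Lem}\label{flow}
Let $A$ be a site or a pair of neighbors, and $\ep>0$. There is a flow $w$ of finite support and without source such that $\|h*\pi_A+w\|_\infty\le|\partial A|^{-1}+\ep$.
\end{Lem}

\begin{proof}
The flow $h*\pi_A$ vanishes at infinity. By the Hahn--Banach theorem, its uniform distance to the space of such $w$ is the supremum of $(h*\pi_A)\cdot g$ over the $g$ with $\|g\|_1\le1$ that annihilate this space. Such a $g$ is the gradient of a real function $\psi$, and
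\[
g=\int\nabla\mathbf 1_{\{\psi>s\}}\,ds,\qquad\|g\|_1=\int|\partial\{\psi>s\}|\,ds .
\]
A set with finite boundary is finite or has a finite complement. For finite $E$ we have $(h*\pi_A)\cdot\nabla\mathbf 1_E=\pi_A(E)$. This is at most $|\partial E|/|\partial A|$, because $|\partial E|\ge4$ when $E\ne\emptyset$ and $|\partial E|\ge6$ when $|E|\ge2$.
\end{proof}

Now let $A$ be $\{x\}$ or $\{x,x'\}$, and $f=\pi_A-\pi_B$. We have $|\hat f|\le CL|k|$, and $|\hat f|^2=1+O(|k|+1/(L|k|))$ for $|k|\ge1/L$. Hence
\[
\|h*f\|_2^2=\int\frac{|\hat f|^2}z\frac{dk}{(2\pi)^2}=\frac{\ln L}{2\pi}+O(1).
\]
By \eqref{usc}, \eqref{spectral} and Lemma \ref{Glim}, the variance of $\sum f_y\phi_y$ is $(\sigma^2+o(1))\ln L$. This contains \eqref{var}.

Let $|\lambda|<b|\partial A|$ and $j=h*f+w$, with $w$ from Lemma \ref{flow} for a small $\ep$. Since $\|h*\pi_B\|_\infty\le C/L$, we have $\|\lambda j\|_\infty\le b'<b$ for large $L$. Also $\|j\|_2^2=(2\pi)^{-1}\ln L+O(1)$. The norm $\|j\|_4$ is bounded because $h\in\ell^4$, and $\|\nabla j\|_2$ is bounded because $\|\nabla(h*f)\|_2=\|f\|_2$. By Fourier transformation, the circulations around faces span a dense subspace of the square summable flows without source. So an arbitrarily small change in $\ell^2$ makes $j$ finitely supported, with the same source and the same bounds. Then $j\cdot\nabla\phi=\sum f_y\phi_y$. Lemma \ref{ineq}(ii) gives the lower bounds in \eqref{one} and \eqref{two}, while \eqref{cut} and Lemma \ref{grid} give the upper bounds.

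It remains to bound $a$. Color the faces as a chessboard. Each edge borders exactly one black face, and we apply \eqref{cut} to this partition. On one face the four increments $\xi_1,\dots,\xi_4$, taken in cyclic order, are exchangeable and have sum $0$. There is one black face for every two sites, so
\[
a\le\tfrac12\av{(\xi_1-\xi_3)^2}_{\rm face}=\tfrac43\av{\xi_1^2}_{\rm face}.
\]
The Fourier series of $e^{-b|n|}$ is proportional to $q(\theta)=(\cosh b-\cos\theta)^{-1}$. Put $s=\sinh b$. By Laplace's formula, $I_n=\frac1{2\pi}\int q^n$ equals $s^{-n}P_{n-1}(\coth b)$, where $P_n$ is the Legendre polynomial. Two integrations by parts give
\[
\av{\xi_1^2}_{\rm face}=\frac{-\int q''q^3}{\int q^4}=\frac{3\int q^6\sin^2\theta}{\int q^4}=\frac35\Big(\frac{I_5\cosh b}{I_4}-1\Big).
\]
With $P_3(x)=(5x^3-3x)/2$ and $P_4(x)=(35x^4-30x^2+3)/8$ we obtain
\begin{equation}\label{abound}
a\le\frac{4s^2+7}{s^2(2s^2+5)}=\frac7{5s^2}\Big(1+\frac{6s^2}{14s^2+35}\Big).
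\end{equation}
The last bracket is smaller than $10/7$. If $s^2/b^2<10/7$, it is also at most $1+\frac{12}{49}b^2\le1+\frac13b^2\le s^2/b^2$. So it never exceeds $s^2/b^2$, and $b^2a\le7/5$. Proposition \ref{Prop1} is proved.

\section{Proof of Proposition \ref{Prop2}}\label{PP2}

We first compare free and zero boundary conditions. For a square $\Ga$, let $\mL^0_\Ga\subset\mL_\Ga$ consist of the gradients that vanish along the perimeter. This group describes the ordinary model with boundary condition $0$, and it increases with $\Ga$. By Lemma \ref{ineq}(i) and \eqref{crude} these measures have a limit $\av{\cdot}^0$ with the lattice symmetries.

The function
\begin{equation}\label{abs}
|\eta_e|=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos\theta\eta_e}{1-\cos\theta}\,d\theta
\end{equation}
is an increasing limit of functions of negative type. By Lemma \ref{ineq}(iii), the number $\Delta(b)=\av{|\eta_e|}-\av{|\eta_e|}^0$ is nonnegative, and
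\[
\frac d{db}\ln\frac{Z_{\mL^0_\Ga}}{Z_\Ga}=\sum_e\big(\av{|\eta_e|}_\Ga-\av{|\eta_e|}_{\mL^0_\Ga}\big)\ge|\Ga|\,\Delta(b).
\]
The logarithm is $O(|\Ga|^{1/2})$ by \eqref{pin}. Hence $\Delta=0$ almost everywhere.

Choose $b'\in(b_R,b)$ with $\Delta(b')=0$. At $b'$ the two means of $1-\cos\theta\eta_e$ are ordered, so by \eqref{abs} they are equal for all $\theta$. Thus $\av{\eta_e^2}=\av{\eta_e^2}^0$. The difference of the two covariance matrices is positive semidefinite and has zero diagonal, so it vanishes. The heights have bounded variance under the boundary condition $0$, by the definition of $b_R$ and Lemma \ref{ineq}(iv). Therefore $\av{\Phi_x^2}$ is bounded, and $a(b')=0$ by \eqref{var}. Another use of Lemma \ref{ineq}(iv) gives $a(b)=0$.

Next we show that defects are very costly when $a=0$. Let $B$ be a block. Faces are identified with their centers. A face is \emph{deep} if it is at distance at least $2r$ from the perimeter of $B$.

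\begin{Lem}\label{defect}
Let $y$ be a deep face and $y'$ a face with $|y-y'|_\infty=r$. Let $Z^{y,y'}$ be the total weight $W$ of the integer functions on the edges of $B$ whose circulation is $2$ around $y$, $-2$ around $y'$, and $0$ around the other faces. For every $p>0$ we have $Z^{y,y'}\le C_pr^{-p}Z_B$ for large $r$, uniformly in $B,y,y'$.
\end{Lem}

\begin{proof}
Put $r_0=2p/b$ and
\[
\chi(y'')=p\,\ln_+\frac r{\max(r_0,|y''-y|)} .
\]
Let $j$ be the sum of the unit circulations around the faces, with coefficients $\chi$. On the configurations considered, $j\cdot\eta=2p\ln(r/r_0)$. We have $\|j\|_\infty\le b/2$ and $\|j\|_2^2\le Cp^2\ln r$, while $\|j\|_4$ and $\|\nabla j\|_2$ are bounded in $r$. Since $a=0$, Lemma \ref{grid} provides a mesh $\ell$ for which $M^\#(j)\le C_pr^p$.

Place the grid so that $y$ lies between two columns of squares and $y'$ between two rows. Our configurations then form a coset of $\mL_B$ inside the product group obtained by cutting $B$ along the grid. For $r>2\ell$ the flow $j$ vanishes on the incomplete squares. Lemma \ref{ineq}(i) gives $Z^{y,y'}(r/r_0)^{2p}\le C_pr^pZ_B$.
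\end{proof}

We now represent the free ensemble on $B$ by curves, following \cite{EL1}. Let each edge $e$ be crossed by $n_e\ge0$ numbered and oriented strands, each of weight $(2\cosh b)^{-1}$. The total weight of the choices with net number $\eta_e$ is
\begin{equation}\label{strand}
\frac1{2\pi}\int_{-\pi}^\pi\frac{e^{-i\theta\eta_e}\,d\theta}{1-\cos\theta/\cosh b}=e^{-b|\eta_e|}\coth b .
\end{equation}
So we recover the free ensemble by requiring that as many strands enter each face as leave it. At each face we match the entering with the leaving strands, uniformly at random. This produces closed curves, and curves with both ends on the perimeter. The weight of the result does not change when a curve is reversed. Hence, given the unoriented curves, the orientations are independent and uniform.

Take $r=\lfloor R^{1/10}\rfloor$. Formula \eqref{strand} at a slightly smaller $b$, together with \eqref{crude}, shows that $n_e$ has a bounded exponential moment. Thus all $n_e$ are at most $r$, with probability $1-o(1)$.

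Suppose that this is so, and that a curve through a deep face $y$ reaches $\ell^\infty$ distance $r$ from $y$. The curve then has a piece that joins $y$ to a face $y'$ as in Lemma \ref{defect} and visits neither face in between. The existence of this piece does not depend on the matchings at $y$ and $y'$, so we sum them out. Reversing the piece preserves the weight and creates the circulations $\pm2$ at $y$ and $\mp2$ at $y'$. The operation is at most $4r$ to one, since the piece is recovered from its strand at $y$ by following the matchings. By Lemma \ref{defect} with $p=30$, this situation has probability at most $CR^2r^2r^{-30}=o(1)$.

On the remaining event, each curve is either a loop within a square of side $2r$, or meets no deep face. Write
\[
\phi=n+\sum_\gamma\pm\psi_\gamma,\qquad n\in\Z,
\]
where $\psi_\gamma$ is the height function of the curve $\gamma$ alone and the signs are the orientations. For a small loop we take $\psi_\gamma=0$ outside its square. For the other curves we take $\psi_\gamma=0$ at distance more than $3r$ from the perimeter.

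These other curves contribute at most $Cr^2$ to each of at most $CrR$ sites, hence $O(r^3/R)$ to $[\phi]_Q$. There are at most $CrR^2$ small loops, and each contributes at most $Cr^4/R^2$ to $[\phi]_Q$. Their signs are independent, so their total contribution has conditional variance $O(r^9/R^2)$. Therefore $[\phi]_Q-n\to0$ in probability for each of the four cells, and Proposition \ref{Prop2} follows.

\section{Proof of Theorem \ref{Th1}}\label{PT1}

For a finite set $A$, let $e(A)$ be the number of edges with both ends in $A$. Let $Z^+(A)$ be the sum of $W(\nabla\psi)$ over the integer functions $\psi\ge0$ that vanish outside $A$, and put $\Theta(A)=\ln Z^+(A)-u_w|A|$. The next lemma is due to Lacoin \cite[Section 3.1]{L1}. We include its short proof.

\begin{Lem}\label{rep}
If $\phi\ge0$ has zero set $A$ in $\La$, then
\begin{equation}\label{lift}
W(\nabla\phi)e^{u|A|}=e^{v|A|-\Theta(A)}\sum_{\psi:\,\psi^+=\phi}W(\nabla\psi),
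\end{equation}
where $\psi=\phi$ outside $\La$. Moreover $c_1e(A)\le\Theta(A)\le c_2e(A)$ for some $c_1,c_2>0$.
\end{Lem}

\begin{proof}
The identity follows from $|\nabla\psi|=|\nabla\psi^+|+|\nabla\psi^-|$. A single site has $Z^+=\sum_{n\ge0}e^{-4bn}=e^{u_w}$, so $\Theta=0$. Since $|\psi_x-\psi_{x'}|\le\psi_x+\psi_{x'}$, strictly if both are positive, $\Theta$ is superadditive and is positive on a pair of neighbors. The set $A$ contains at least $e(A)/7$ disjoint such pairs, whence the lower bound. For the upper bound, $\Theta$ is additive over connected components. Keeping only the edge to the left of each site gives $Z^+(A)\le C^{|A|}$, and a component with more than one site has $|A|\le2e(A)$.
\end{proof}

Let $0<v\le1$, and let $B$ and $\Phi_x$ be as in Proposition \ref{Prop1}. For a real $m$ with $0\le m\le L/4$, put
\[
p_1=\min_{x\in B}P(\Phi_x\le-m),\qquad p_2=\max_{\langle x,x'\rangle\subset B}P(\Phi_x\le-m,\ \Phi_{x'}\le-m).
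\]
The following criterion has an error of order $\ln L$, where fixing the heights around $B$ would cost an amount of order $L$.

\begin{Lem}\label{criterion}
We have $F(u_w+v)\ge vp_1-2c_2p_2-CL^{-2}\ln L$, with $C$ independent of $v$ and $m$.
\end{Lem}

\begin{proof}
For an integer function $\psi$ on $B$, let
\[
U_B(\psi)=v\sum_x\mathbf 1\{\psi_x\le0\}-c_2\sum_{\langle x,x'\rangle}\mathbf 1\{\psi_x\le0,\ \psi_{x'}\le0\},
\]
where sites and edges on the perimeter count for $1/2$, and corners for $1/4$. For $\mathbf n\in\Z^4$ define a function $Y_{\mathbf n}$ of the gradient in $B$ as follows. It equals $e^{U_B(\psi)}$ if the gradient comes from a function $\psi$ with $|\psi|\le L$ and corner values $\mathbf n$. Otherwise it equals $0$.

Reflection positivity gives $\av{Y}^2\le\av{Y\,Y'}$ whenever $Y$ lives on one side of a line of sites and $Y'$ is its mirror image. Applying this $2k$ times, we bound $\av{Y_{\mathbf n}}^{4^k}$ by the mean of the product of the $4^k$ reflected copies of $Y_{\mathbf n}$ that fill a square $B'$ of side $2^kL$. Adjacent copies agree at their common corners. So, when the product is not $0$, it equals $e^{U_{B'}(\psi)}$, where $\psi$ is the height function with the prescribed value at the origin, and $|\psi|\le L$ on $B'$.

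Condition on $\psi$ along the perimeter of $B'$, and then replace these boundary values by $0$. This changes all energies by $O(2^kL^2)$. By Lemma \ref{rep}, with $\La$ the interior of $B'$,
\[
\av{Y_{\mathbf n}}^{4^k}\le e^{C2^kL^2}\,\Xi(\La,0)/Z(\La).
\]
Letting $k\to\infty$ we obtain $\av{Y_{\mathbf n}}\le e^{L^2F}$.

Now take $\psi_x=\lceil\Phi_x+m\rceil$, which has the same gradient as $\phi$. Let $\mathcal G$ be the event that $|\psi|\le L$ on $B$. Summation over $\mathbf n$ gives
\[
\av{e^{U_B(\psi)}\mathbf 1_{\mathcal G}}\le(2L+1)^4e^{L^2F}.
\]
By \eqref{one}, $P(\mathcal G^c)\le Ce^{-cL}$, while $|U_B|\le CL^2$. Jensen's inequality, conditionally on $\mathcal G$, yields $\av{U_B(\psi)}\le L^2F+C\ln L$. Finally $\av{U_B(\psi)}\ge L^2(vp_1-2c_2p_2)$.
\end{proof}

We can now prove the lower bound in \eqref{crit}. By Proposition \ref{Prop1} we have $\omega=4b^2a/\pi\le28/(5\pi)<2$, that is, $2b\sigma<1$. Put
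\[
\lambda_*=\min(6b,2/\sigma)>4b,\qquad s=\frac2{\lambda_*}+\frac{\lambda_*\sigma^2}2\ge\lambda_*\sigma^2,\qquad m=s\ln L .
\]
Chebyshev's inequality and \eqref{two}, with $\lambda\uparrow\lambda_*$, give $p_2\le L^{-2+o(1)}$.

To bound $p_1$, let $0<\lambda<4b$. By \eqref{one}, under the measure tilted by $e^{-\lambda\Phi_x}$ the variable $-\Phi_x/\ln L$ tends to $\lambda\sigma^2$ in probability, uniformly in $x$. Undoing the tilt, we get for $\ep>0$
\[
P\big(\Phi_x\le-(\lambda\sigma^2-\ep)\ln L\big)\ge L^{-\lambda^2\sigma^2/2-\lambda\ep-o(1)} .
\]
The rest of the way is covered by a spike. Lowering $\phi_x$ by $n$ lowers $\Phi_x$ by $n(1-|B|^{-1})$ and multiplies the weight by at least $e^{-4bn}$. We need $n=(s-\lambda\sigma^2+\ep)\ln L+O(1)$. Letting $\ep\downarrow0$ and $\lambda\uparrow4b$ we obtain
\[
L^2p_1\ge L^{\gamma-o(1)},\qquad\gamma=2+\omega-4bs=\Big(1-\frac{4b}{\lambda_*}\Big)\big(2-2b\lambda_*\sigma^2\big)>0 .
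\]
Inserting the two possible values of $\lambda_*$ shows that $2/\gamma=\nu$. By Lemma \ref{criterion}, $L^2F\ge vL^{\gamma-o(1)}-L^{o(1)}$. For $L=\lceil v^{-1/\gamma-\ep}\rceil$ and small $v$ the right side exceeds $1$. So $F\ge v^{\nu+o(1)}$. Since $F$ is nondecreasing, $F(u)>0$ for all $u>u_w$.

For the upper bound, \eqref{lift} shows that $Z(\La)/\Xi(\La,0)$ is the mean of $e^{-v|A|+\Theta(A)}$ under $\mu_\La(\cdot\mid0)$. Let $\rho'$ be the limiting probability that two given neighbors both touch the wall. Jensen's inequality gives
\begin{equation}\label{Fup}
F\le v\rho_0-2c_1\rho' .
\end{equation}
Let $r_n$ be the probability in $\La$ that $\phi_0=0$ and that the lowest neighbor of $0$ has height $n$. Raising $\phi_0$ to $n$ shows that $r_n\le e^{u-4bn}$. Lowering that neighbor to $0$ increases $\sum|\nabla\phi|$ by at most $2n$, so
\[
r_n\le e^{2bn}\sum_{|x|=1}\mu_\La(\phi_0=\phi_x=0\mid0).
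\]
Summing the smaller of the two bounds over $n$ and passing to the limit, we get $\rho_0\le C\rho'^{2/3}$. Then \eqref{Fup} gives $F\le v\rho_0-c\rho_0^{3/2}\le Cv^3$.

The finite volume free energies are convex in $u$, and their derivatives tend to $\rho_0$. Hence $F'(u-)\le\rho_0(u)\le F'(u+)$. By continuity $F(u_w)=0$, and so
\[
0<F(u_w+v)/v\le\rho_0(u_w+v)\le F(u_w+2v)/v=O(v^2).
\]
As $\rho_0$ is nondecreasing, $\rho_0=0$ and $F=0$ for $u\le u_w$. With Proposition \ref{Prop2} this proves (3), and the part of (1) that concerns $F$ and $\rho_0$.

We come to the Gibbs states. Any Gibbs state gives positive probability to $\{\phi_0=0\}$ and, by FKG, dominates every $\mu_\La(\cdot\mid0)$. So none exists when $\rho_0=0$.

Let $u>u_w$, and allow the height $+\infty$ for the moment. The measures $\mu_\La(\cdot\mid0)$ increase to a translation invariant limit $\mu_u$. For two distant decreasing local events, the probability of the intersection is at least the product of the probabilities, by FKG. It is at most the product of their probabilities in two large separated boxes with boundary condition $0$. Hence $\mu_u$ is mixing.

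By Jensen's inequality, the mean of $\frac b2\sum|\nabla\phi|$ in $\La$ is at most the increase of $\ln\Xi(\La,0)$ when $b$ is halved, which is $O(|\La|)$. So under $\mu_u$ a finite height almost surely has no infinite neighbor. Since $\mu_u$ is mixing and $\rho_0>0$, all heights are finite. Thus $\mu_u$ is a Gibbs state with integrable gradient, which completes (1).

The probability of a decreasing local event under $\mu_u$ is an infimum of continuous increasing functions of $u$. Therefore $\mu_u$ and $\rho_0$ are right continuous in $u$, and $\rho_0(u)=F'(u+)$.

The conditional probability of $\{\phi_0=0\}$, given the four neighboring heights $n_1,\dots,n_4$, is
\[
g=\Big(1+e^{-u}\sum_{k\ge1}\exp\Big(-b\sum_{i=1}^4(|k-n_i|-n_i)\Big)\Big)^{-1}.
\]
It is strictly decreasing in each $n_i$. We extend it to infinite heights by monotone limits.

\begin{Lem}\label{unique}
Let $u>u_w$, and let $\mu'$ be a translation invariant probability measure, possibly with infinite heights, which dominates $\mu_u$. If $\mu'(g)\ge\rho_0(u)$, then $\mu'=\mu_u$.
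\end{Lem}

\begin{proof}
Couple the two measures so that $\phi\le\phi'$. Then $g(\phi')\le g(\phi)$, strictly unless the four heights agree. Since $\mu_u(g)=\rho_0(u)$, they agree almost surely. The same holds around every site.
\end{proof}

Suppose that $\rho_0$ is continuous at $u$, and let $\mu'$ be a translation invariant Gibbs state with integrable gradient. For $x$ on the boundary of the centered square $\La$ of side $N$, the variables $|\phi_x-\phi_0|/N$ are uniformly integrable and tend to $0$ in probability, uniformly in $x$. So the sum of the boundary heights is $o(|\La|)$ in probability. Such boundary conditions do not affect the free energy at any value of $u$. Since $F$ is differentiable at $u$, convexity gives $\mu'(g)=\mu'(\phi_0=0)=\rho_0(u)$. Lemma \ref{unique} now gives (2), and Theorem \ref{Th1} is proved.

\medskip

Finally we justify Remark 5. On $\Z^d$, $d\ge3$, Lemmas \ref{flow} and \ref{rep} hold with the same proofs, with $4$ and $6$ replaced by $2d$ and $4d-2$, and $u_w=-\ln(1-e^{-2db})$. The flow $h$ is now square summable. Consider the ordinary model with boundary condition $m$. Comparison with independent edges, by Lemma \ref{ineq}(i), shows that two given neighbors are both nonpositive with probability at most $C_\lambda e^{-\lambda m}$, for any $\lambda<(4d-2)b$. A spike shows that one site is nonpositive with probability at least $\frac12e^{-2dbm}$. Jensen's inequality and \eqref{lift} give
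\[
F\ge\tfrac12ve^{-2dbm}-C_\lambda e^{-\lambda m}.
\]
The argument that follows \eqref{Fup} gives $\rho_0\le C\rho'^{\,d/(2d-1)}$. Optimizing both bounds, we find $F=v^{(2d-1)/(d-1)+o(1)}$ as $v\downarrow0$, for every $b>0$.

\section{Proof of Theorem \ref{Th2}}\label{PT2}

Let $\T$ be the torus of side $N$. Let $\mu_\T$ be the Gibbs measure for the energy \eqref{H} on $\T$, with the restriction $0\le\phi_x\le\sqrt N$, and let $\Xi_\T$ be its partition function. Setting one row and one column to $0$ changes the energy by $O(N^{3/2})$. In the other direction, $\Xi_\T$ is at least a product of partition functions of squares of fixed size with boundary condition $0$. Hence, for $u>u_w$ and $\La$ a square of side $N-1$,
\begin{equation}\label{torus}
\ln\Xi_\T=\ln\Xi(\La,0)+o(N^2)\ge\ln Z_\T-o(N^2).
\end{equation}
Here $Z_\T$ refers to the free ensemble on the torus, and the inequality follows from $F\ge0$ and \eqref{pin}.

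\begin{Lem}\label{toruslim}
If $u>u_w$ and $\rho_0$ is continuous at $u$, then $\mu_\T\to\mu_u$ as $N\to\infty$.
\end{Lem}

\begin{proof}
Let $\mu'$ be a limit point, infinite heights being allowed. It is translation invariant and dominates $\mu_u$, by FKG. By \eqref{torus} and convexity, $\mu'(\phi_0=0)=\rho_0(u)$. By FKG again, $\mu'(\phi_0=0)\le\mu'(g(\phi\wedge m))$ for every $m$. Let $m\to\infty$ and apply Lemma \ref{unique}.
\end{proof}

Fix $b>b_R$ and $\ep$. A block is \emph{good at level} $n$ if the averages over its four cells are all at distance less than $\ep$ from the integer $n$. It is \emph{bad} if it is good at no level. There is $d_0>0$, depending only on $\ep$, such that $D_B\ge d_0$ on bad blocks. Let $N$ be a multiple of $4R$, and let $\mathcal B$ be the event that the $n_*=(N/2R)^2$ translates of a given block by $2R\Z^2$ are all bad.

\begin{Lem}\label{allbad}
For every $\kappa>0$ there exist $R$ and $v_0>0$ such that, for $0<v<v_0$, we have $\mu_\T(\mathcal B)\le e^{-\kappa n_*+o(N^2)}$.
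\end{Lem}

\begin{proof}
We shall take $v_0\le R^{-2}$, so that $vN^2\le4n_*$. Let $A$ be the zero set of $\phi$. On $\mathcal B$ we have $A\ne\T$, so \eqref{lift} and the lower bound on $\Theta$ remain valid. A function $\psi$ with $\psi^+=\phi$ has its maximum between $1$ and $\sqrt N$. Thus each gradient arises from at most $\sqrt N$ pairs $(\phi,\psi)$. We split $\mathcal B$ into three parts.

First let $e(A)>\kappa_1n_*$, where $\kappa_1=(\kappa+4)/c_1$. By Lemma \ref{rep} this part has weight at most $\sqrt Ne^{-\kappa n_*}Z_\T$, which suffices by \eqref{torus}.

Second, let $|A|>\ep_1N^2$, where $\ep_1$ is chosen below in terms of $b$ and $d_0$ only. For $v\le\theta\le1/2$, Chebyshev's inequality, \eqref{torus} and \eqref{crit} bound its probability by
\[
\exp\big(N^2(F(u+\theta)-\theta\ep_1+o(1))\big)\le\exp\big(N^2(C\theta^3-\theta\ep_1+o(1))\big).
\]
Fix $\theta$ with $C\theta^2\le\ep_1/2$ and require $v_0\le\theta$. The bound is then sufficient when $R$ is large.

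In the third part $e(A)\le\kappa_1n_*$ and $|A|\le\ep_1N^2$. Let $I$ be the set of isolated points of $A$, so that $|A\setminus I|\le2\kappa_1n_*$. We have
\[
W(\nabla\phi)e^{u|A|}=e^{v|I|+u|A\setminus I|}\sum_\psi W(\nabla\psi),
\]
where now $\psi$ is obtained from $\phi$ by lowering only the sites of $I$. The depths have independent geometric weights. By Markov's inequality, at least half of the sum comes from the $\psi$ with $\|\psi-\phi\|_1\le C\ep_1N^2$. For these $\psi$, summing over the $n_*$ blocks,
\[
\sum_BD_B(\psi)\ge\sum_BD_B(\phi)-CR^{-2}\|\psi-\phi\|_1\ge(d_0-C\ep_1)n_*\ge\tfrac12d_0n_* ,
\]
the last step being the choice of $\ep_1$. We apply Lemma \ref{ineq}(iii) to $\tau\sum_BD_B$, $\tau>0$, cutting the torus into these blocks and single edges. The weight of the third part is then at most
\[
2\sqrt N\,Z_\T\,e^{(4+2u\kappa_1-\tau d_0/2)n_*}\Big(\frac{\av{e^{\tau D_B}}_B}{\av{e^{-\tau D_B}}_B}\Big)^{n_*}.
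\]
Choose $\tau$ with $\tau d_0/2\ge5+\kappa+2(u_w+1)\kappa_1$. By Proposition \ref{Prop2} the last ratio is at most $e$ for large $R$, and \eqref{torus} ends the proof.
\end{proof}

The measure $\mu_\T$ is reflection positive with respect to lines of sites. We use the chessboard estimate \cite{FILS}, \cite[Theorem 5.8]{Bi} in the following form. Let the torus be tiled by $n_*$ closed squares, an even number in each direction, and consider an event in a square which is invariant under the reflections of that square. Then the probability that it occurs in $k$ given squares is at most the $k/n_*$ power of the probability that it occurs in all of them.

Among any $k$ blocks, at least $k/4$ are translates of each other by $2R\Z^2$. So Lemmas \ref{toruslim} and \ref{allbad} give
\begin{equation}\label{peierls}
\mu_u(k\text{ given blocks are all bad})\le e^{-\kappa k/4}
\end{equation}
at the points of $(u_w,u_w+v_0)$ where $\rho_0$ is continuous. These points are dense and $\mu_u$ is right continuous. Hence \eqref{peierls} holds on the whole interval.

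Index the blocks by $\Z^2$. Nearest neighbors share two cells, so if both are good they have the same level. If two blocks are not joined by a path of good blocks, then one of them is bad, or one of them is surrounded by a $*$-connected circuit of bad blocks, or there is an infinite $*$-connected set of bad blocks. For large $\kappa$, the Peierls argument and \eqref{peierls} show that this has probability at most $\ep$, wherever the two blocks are.

Let $q_n$ be the probability that a block is good at level $n$. Sending one block to infinity and using the mixing property, we get $\sum_nq_n^2\ge1-\ep$. Hence $q_n\ge1-\ep$ for a unique $n=n(u)$, and \eqref{level} holds with $Q$ a cell. Since $1-\ep>1/2$, and $\mu_u$ is stochastically decreasing and right continuous in $u$, the function $n$ is nonincreasing and right continuous. This proves (1).

Suppose that $n(u)$ stays bounded as $u\downarrow u_w$. The heights are nonnegative, so with probability at least $1/2$ all heights in $Q$ are below a fixed constant. Then $\rho_0(u)=\mu_u(g)$ stays away from $0$, contrary to Theorem \ref{Th1}(3). This proves (2).

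Finally let $u_i$ be a jump of $n$. The monotone limit $\mu'=\lim_{u\uparrow u_i}\mu_u$ is a translation invariant Gibbs state at $u_i$, and it dominates $\mu_{u_i}$. It satisfies \eqref{level} with the level $n(u_i-)>n(u_i)$, so $\mu'\ne\mu_{u_i}$. By Lemma \ref{unique},
\[
F'(u_i-)=\rho_0(u_i-)=\mu'(g)<\rho_0(u_i)=F'(u_i+).
\]
This is (3), and Theorem \ref{Th2} is proved.

\end{document}
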